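# The soul theorem for topologically nice Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete noncompact Alexandrov space of nonnegative curvature whose iterated spaces of directions are spheres is homeomorphic to an open disk bundle over its soul. This is the open-disk form of a conjecture of Yamaguchi, in every dimension and codimension. The main geometric step is a splitting theorem which assumes no lines. It shows that every blow-up along the soul is a metric product.

## 1. Introduction

Cheeger and Gromoll [CG] proved that an open manifold of nonnegative sectional curvature is diffeomorphic to a vector bundle over its soul. For a complete noncompact Alexandrov space $X$ of nonnegative curvature, Perelman [P1] constructed a soul $S$ and a 1-Lipschitz deformation retraction $\varphi:X\to S$, the Sharafutdinov retraction. In general $X$ is not a bundle over $S$.

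An Alexandrov space is *topologically nice*, or simply *nice*, if all its iterated spaces of directions $\Sigma_x,\ \Sigma_\xi\Sigma_x,\dots$ are homeomorphic to spheres. Every noncollapsed limit of Riemannian manifolds with a lower sectional curvature bound is nice [K1]. Yamaguchi's conjecture [Y], as formulated by Li and Rong [LR], says that if $X$ is nice, then a tubular neighborhood of $S$ is a disk bundle over $S$. It was known in the following cases:

- $\dim X\le 3$ (Shioya–Yamaguchi [SY]) and $\dim X=4$ (Yamaguchi [Y]; see also Ge [G]);
- $S$ has codimension one [SY, Y] or two (Li [L], Li–Rong [LR]);
- every normal direction at some regular point of $S$ is tangent to a ray [LR, Theorem E].

The fiber bundle theorems for collapsing Alexandrov spaces [F, JY] assume that the base has only mild singularities. The soul of a nice space can have arbitrarily small cone angles.

**Theorem A.** *Let $X$ be a complete noncompact nice Alexandrov space of nonnegative curvature, with a soul $S$ of codimension $k$. Then $S$ is a closed topological manifold. For all small $\varepsilon>0$, both $X$ and the open tube $B_\varepsilon(S)$ are homeomorphic to the total space of a locally trivial $\mathbb R^k$-bundle over $S$.*

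In particular, a contractible $X$ is homeomorphic to Euclidean space. The theorem applies to every noncompact, noncollapsed pointed limit of complete Riemannian manifolds with $\sec\ge-\delta_i$, where $\delta_i\to0$.

Niceness cannot be weakened to being a manifold. Let $P$ be the Poincaré homology sphere. Then $S^1\times\operatorname{Cone}(P)$ is a manifold by the double suspension theorem, but its end has fundamental group $\mathbb Z\times\pi_1(P)$.

Theorem A rests on the following rigidity theorem.

**Theorem B.** *Let $Y$ be a nonnegatively curved Alexandrov space that is a topological manifold. Let $Y_0\subset Y$ be a closed convex subset without boundary, with $0<\dim Y_0<\dim Y$. Suppose that both spaces have Euclidean volume growth and that $\psi:Y\to Y_0$ is a 1-Lipschitz retraction. Then $Y$ is isometric to a product $Y_0\times F$, and $\psi$ is the projection.*

By the stability theorem, these hypotheses hold for every blow-up along a soul. This gives:

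**Corollary C.** *Let $X$ be a complete noncompact nonnegatively curved Alexandrov space that is a topological manifold, with $\dim S>0$. For any $p_i\in S$ and $\lambda_i\to\infty$, a subsequence of $(\lambda_iX,\lambda_iS,p_i)$ converges to a pair $(Y_0\times F,\ Y_0\times\{o\})$, and $\varphi$ converges to the projection.*

Corollary C is an infinitesimal form of Perelman's conjecture that $\varphi$ is a submetry. We do not prove that conjecture, or its consequence that positive curvature on an open set forces $S$ to be a point. Our bundle projection need not be $\varphi$, and we do not show that the *closed* tube is a closed disk bundle.

Theorem B is proved in §§3–4. In §§5–6 we glue the resulting local products into a bundle structure on $B_\varepsilon(S)$. The distance from $S$ can have critical points farther out, so §7 identifies $X$ with the tube by computing its fundamental group at infinity.

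## 2. Background

Alexandrov spaces are complete and finite dimensional. *Geodesic* means shortest path, and *short* means 1-Lipschitz. We write $|xy|$ for distance and $d_A$ for the distance from a set $A$.

A closed subset is *convex* if any two of its points are joined by some geodesic in it. Its boundary is its boundary as an Alexandrov space. A nonnegatively curved space has *Euclidean volume growth* if its asymptotic cone has the same dimension as the space.

The Busemann function $b_c(x)=\lim_{t\to\infty}(|x\,c(t)|-t)$ of a ray $c$ is concave. A geodesic is *calibrated* by $b_c$ if $b_c$ decreases along it at unit rate. A calibrated ray starts at every point, so $b_c$ is, up to a constant, the distance from a sublevel set.

A map $u=(d_{A_1},\dots,d_{A_l})$, with the $A_j$ closed, is *regular* at $x$ if there is a closed set $A_0$ such that any two geodesics from $x$ to different $A_j$, $0\le j\le l$, form an angle $>\pi/2$. This condition is open, also under Gromov–Hausdorff convergence.

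We use the following known results.

**(F1) Fibration** [P2, K2]. A regular map is locally a product projection. A proper regular map is a fiber bundle.

**(F2) Stability** [P1, K2]. Suppose that $X_i\to Y$ in the pointed sense, without collapse and with a common lower curvature bound. Then every ball in $Y$ has open embeddings into $X_i$, for large $i$, that converge to the identity. They preserve boundaries, and their images contain the corresponding slightly smaller balls.

If $u$ is regular at $y$ and $u_i$ is defined by sets $A_j^i\to A_j$, then near $y$ there are such embeddings $\theta_i$ with $u_i\theta_i=u$. Every point of an Alexandrov space has a neighborhood homeomorphic to its tangent cone.

**(F3) Singular sets** [BGP, P1, P2]. In a $d$-dimensional Alexandrov space, the points with Euclidean or half-space neighborhoods form a connected manifold, whose complement has dimension at most $d-2$. Top-degree compactly supported cohomology and locally finite homology can therefore be computed on this manifold. In particular, $H_c^d(\,\cdot\,;\mathbb Z_2)\ne0$ exactly when the boundary is empty.

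The points whose tangent cone does not split off $\mathbb R^l$ have Hausdorff dimension at most $l-1$. Those with Euclidean tangent cone form a dense connected set [Pe1]. A space of curvature $\ge1$ and dimension $\ge2$ has connected or empty boundary.

**(F4) Normal directions and flat rectangles** ([Y]; see [L, Lemma 1.2 and Theorem 0.5]). If $p$ is a non-boundary point of a convex set $C$, then a direction at distance $\ge\pi/2$ from $\Sigma_pC$ is perpendicular to all of $\Sigma_pC$.

Let $\Omega$ be a convex set in a nonnegatively curved space, and let $d_{\partial\Omega}$ be constant along a geodesic $[pq]\subset\Omega$. Let $\alpha$ be a geodesic from $p$ to $\partial\Omega$ perpendicular to $[pq]$. Then $[pq]$ and $\alpha$ are sides of an isometrically embedded flat rectangle, whose side at $q$ is a geodesic to $\partial\Omega$.

**(F5) Quotients of joins** [RW, Theorem A]. Let $P,Q$ be mutually perpendicular closed convex subcones of positive dimension in a nonnegatively curved cone $T$, with $\partial P=\emptyset$. Then $\dim P+\dim Q\le\dim T$. If equality holds and $\partial Q=\emptyset$, then
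$$T=(\hat P\times\hat Q)/\Gamma,\qquad P=\hat P/\Gamma,\qquad Q=\hat Q/\Gamma .$$
Here $\hat P,\hat Q$ are nonnegatively curved cones, and the finite group $\Gamma$ acts effectively on each of them by isometries fixing the apex.

**(F6) Concave functions** [Pe2]. On a space without boundary, the gradient flow $\Phi_\tau$ of a Lipschitz concave function $f$ is short. It satisfies
$$df(\xi)\le\langle\nabla f,\xi\rangle,\qquad \tfrac12\tfrac{d^+}{d\tau}|\Phi_\tau(x)\,w|^2\le f(\Phi_\tau (x))-f(w).$$
If $f$ attains its maximum, the flow converges to a short retraction onto the maximum set. If $f$ has sublinear growth, it is constant, because it is concave along quasigeodesics and these exist for all time in every direction.

**(F7) Deformation of embeddings** [EK]. Let $K\subset O$ be a compact set and an open set in a manifold $M$. For open embeddings $e:O\to M$ near the inclusion, there are isotopies $H_t(e)$ of $M$, supported in $O$ and continuous in $(t,e)$, such that $H_0(e)=\mathrm{id}$ and $H_1(e)|_K=e|_K$. The isotopy is constant when $e$ is the inclusion. If $e$ is the identity on the part of $O$ in a prescribed neighborhood of a closed set, the isotopy can be taken to fix that set.

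**(F8) Open collars** [S1]. Let $W$ be a connected noncompact topological manifold of dimension $\ge5$ with compact boundary. Suppose that $\partial W\to W$ is a homotopy equivalence, and that the fundamental group at infinity is stable and maps isomorphically to $\pi_1(W)$. Then $W\cong\partial W\times[0,\infty)$.

**The soul** [P1]. The function $b(x)=\lim_{t\to\infty}(d(x,\partial B_t(o))-t)$ on $X$ is proper and concave. Up to a constant it is the distance from a sublevel set. Let $C_0$ be its maximum set, so that $\dim C_0<\dim X$. If $\partial C_i\ne\emptyset$, let $C_{i+1}$ be the maximum set of the concave function $d_{\partial C_i}$ on $C_i$. Each $C_i$ contains all geodesics between its points, and the last one is $S$.

The successive gradient flows give the Sharafutdinov deformation. By (F6), $d_S$ strictly decreases along each trajectory whenever the trajectory moves.

**Lemma 2.1.** *The function $d_{C_0}$ is regular on $X\setminus C_0$. For small $\varepsilon$, the function $d_S$ is regular on $\{0<d_S\le\varepsilon\}$.*

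*Proof.* At $x\notin C_0$, the function $b$ has positive derivative along every geodesic to a point of $C_0$. By the first variation formula, we may take a sublevel set of $b$ as $A_0$, for both $d_{C_0}$ and $d_S$. If $x\in C_i\setminus C_{i+1}$ is close to $S$, then $x\notin\partial C_i$, and the same argument works with $A_0=\partial C_i$. ∎

## 3. Convex sets, rays and cones

All spaces in §§3–4 are nonnegatively curved.

**Lemma 3.1.** *Let $C\subset Y$ be closed, convex and without boundary. Let $p$ denote any nearest point of $C$ to $x$.*

*(a) We have $|xy|^2\le|xp|^2+|py|^2$ for $y\in C$. Hence $b_c(x)\le b_c(p)$ for every ray $c$ in $C$.*

*(b) For a geodesic $c$ starting in $C$, the ratio $d_C(c(t))/t$ is nonincreasing. In particular, a geodesic initially tangent to $C$ stays in $C$.*

*(c) If a Lipschitz concave function satisfies $f(x)\le f(p)$ for all $x$, then its gradient flow preserves $C$.*

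*Proof.* Part (a) is (F4) together with hinge comparison.

For (b), put $y=c(0)$, $x=c(t)$ and $d=|xp|>0$. By (a),
$$\cos\angle yxp\le\frac{t^2+d^2-|py|^2}{2td}\le\frac dt .$$
The first variation formula now gives $(d_C\circ c)'\le (d_C\circ c)/t$ almost everywhere.

For (c), let $x\to y\in C$. Passing to the tangent cone shows that $|yp|\le(1+o(1))|yx|$. So $f$ and $f|_C$ have the same ascending slope at $y$. The direction of steepest ascent is unique, so their gradients agree. Uniqueness of gradient curves finishes the proof. ∎

Fix a base point $o$. The asymptotic cone is the cone over the rays from $o$ with the limiting comparison angle $\angle_\infty$, rays at angle zero being identified. Monotonicity of comparison angles shows that the map $c(t)\mapsto t[c]$, from the union of these rays onto the asymptotic cone, is short. It also gives, for rays $c,v$ from $o$,
$$b_v(c(t))\ge-t\cos\angle_\infty(c,v).\tag{1}$$

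Call a ray *simple* if no other ray with the same origin has angle $\angle_\infty=0$ with it. By (1), a simple ray $c$ is the only ray from $c(0)$ calibrated by $b_c$.

**Lemma 3.2.** *Let $C$ have Euclidean volume growth and dimension $d\ge1$.*

*(a) Busemann functions separate the points of $C$.*

*(b) At every point, the directions of simple rays have positive outer $(d-1)$-dimensional measure.*

*Proof.* (a) Let $x\ne y$. By the short map above and volume convergence, the union of the rays from any point has density one at infinity. So a ray from $x$ and a ray from $y$ meet at some distant point $w$. Say $|xw|\ge|yw|$, and let $c$ be the ray from $x$. Then
$$b_c(y)\le|yw|-|xw|\le0=b_c(x).$$
If equality held, $[yw]$ followed by $c$ would be a ray, and $|yw|=|xw|$. Geodesics do not branch, so this would force $x=y$.

(b) Let $U_1,U_2$ be disjoint compact sets of rays from $o$. Let $D$ be the intersection of their images in the link of the asymptotic cone, and let $V$ be the volume of the unit cone over $D$.

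For $j=1,2$, take the union of the initial segments of length $r$ of the rays in $U_j$ that map into $D$. These two sets meet only at $o$, and each has volume at least $Vr^d$. After rescaling by $1/r$, both converge to the unit cone over $D$. Weak convergence of volume [BGP] gives $2V\le V$, so $D$ is null.

Countably many pairs $(U_1,U_2)$ separate all rays. Hence almost every point of the link is represented by a simple ray. The map from initial directions to the link is short, and (b) follows. ∎

The next lemma is a noncompact version of the classical rigidity of short surjections, which is also used in [L].

**Lemma 3.3.** *Let $C\subset Y$ be closed, convex, without boundary and of Euclidean volume growth. Let $\sigma:C\to Y$ be short, with $b_v\circ\sigma\le b_v$ for every ray $v$ in $C$.*

*(a) We have $|z\,\sigma(z)|=o(|oz|)$ as $z\to\infty$.*

*(b) If $\sigma(C)\subset C$, then $\sigma$ is the identity.*

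*Proof.* (a) Any blow-down of $\sigma$ is a short map of asymptotic cones fixing the apex. It sends a unit vector $[v]$ to a vector $w$ with $|w|\le1$. Since $b_v(\sigma v(t))\le-t$, inequality (1) gives $\langle w,[v]\rangle\ge1$. So $w=[v]$, and every blow-down is the inclusion.

(b) By (F2) and compactness, there is $L$ such that every ball $B_r(z)\subset C$ contracts in $B_{Lr}(z)$. Since $C$ is a finite-dimensional ANR, (a) implies that $\sigma$ is properly homotopic to the identity. It therefore preserves the mod 2 fundamental class and is surjective.

Let $\beta$ be the infimum of the $b_v$ over the rays from $o$ in $C$. The sets $\Omega=\{\beta\ge-R\}\cap C$ are compact and exhaust $C$, and $\sigma^{-1}(\Omega)\subset\Omega$. A right inverse of $\sigma$ is thus a noncontracting self-map of the compact space $\Omega$, and hence a bijective isometry. So $\sigma$ restricts to an isometry of $\Omega$.

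Every point is recurrent under an isometry of a compact space. Therefore $b_v\circ\sigma\le b_v$ is an equality, and Lemma 3.2(a) gives $\sigma=\mathrm{id}$. ∎

**Lemma 3.4.** *In the equality case of (F5), with $\partial Q=\emptyset$, suppose that $T$ is a topological manifold. Then $T=P\times Q$.*

*Proof.* Put $m=\dim P$ and $k=\dim Q$, and use integer coefficients. Choose an open $k$-cell $U\subset\hat Q$ disjoint from its $\Gamma$-translates. Then $\hat P\times U$ is an open subset of the contractible manifold $T$. Alexander duality in these two manifolds gives compatible isomorphisms
$$H_c^k(U)\cong H_m(\hat P,\hat P\setminus o),\qquad H_c^k(Q)\cong H_m(T,T\setminus Q)\cong H_m(P,P\setminus o).$$
Under them, the map $H_c^k(U)\to H_c^k(Q)$ becomes the map $q_*$ induced by the quotient $q:\hat P\to P$.

By (F3), this is a surjection from $\mathbb Z$ onto a nonzero group. The group $H_m(P,P\setminus o)$ is the top locally finite homology of the cone $P$, so it is torsion free. Thus $q_*$ is an isomorphism of infinite cyclic groups. In particular, $\Gamma$ fixes a generator $\alpha$ of its domain.

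Over a generic manifold point of $P$, the map $q$ is a $|\Gamma|$-sheeted covering. The local class of $q_*\alpha$ there is therefore divisible by $|\Gamma|$. By (F3), this local class is a generator. Hence $|\Gamma|=1$. ∎

## 4. Proof of Theorem B

Put $m=\dim Y_0$ and $k=\dim Y-m$. For a ray $c$ in $Y_0$ and a nearest point $p\in Y_0$ to $x$, shortness of $\psi$ and Lemma 3.1(a) give
$$b_c(\psi (x))\le b_c(x)\le b_c(p).\tag{2}$$

### Step 1. One fiber

Fix $o\in Y_0$, and let $\beta$ be the infimum of the $b_c$ over the rays from $o$ in $Y_0$. Consider the Busemann functions on $Y$ of all rays in $Y_0$, normalized to vanish at $o$. Choose a sequence $b_1,b_2,\dots$ that is dense among them for locally uniform convergence. Let $\chi:\mathbb R\to\mathbb R$ be short, strictly increasing and strictly concave. Set
$$f=\beta+\sum_{j\ge1}2^{-j-1}\chi(b_j).$$

This function is Lipschitz and concave. On $Y_0$ it tends to $-\infty$, since $\beta(y)\le-(1-o(1))|oy|$. By Lemma 3.2(a) and strict concavity of $\chi$, its restriction to $Y_0$ has a unique maximum point $y_0$. By (2), $y_0$ is also a maximum point on $Y$.

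Let $F$ be the maximum set of $f$ in $Y$. It is convex, and (2) shows that:

- $\psi^{-1}(y_0)\subset F$;
- $y_0$ is the only nearest point of $Y_0$ to any point of $F$;
- $b_c$ is constant on $F$ for every ray $c$ in $Y_0$.

So $F$ is perpendicular to $Y_0$ at $y_0$, and $\dim F\le k$ by (F5). The composition
$$(Y_0,Y_0\setminus y_0)\longrightarrow(Y,Y\setminus F)\xrightarrow{\ \psi\ }(Y_0,Y_0\setminus y_0)$$
is the identity. Alexander duality therefore gives
$$H_c^k(F;\mathbb Z_2)\cong H_m(Y,Y\setminus F;\mathbb Z_2)\ne0.$$
Hence $F$ has dimension $k$ and no boundary. By Lemma 3.4, $T_{y_0}Y=T_{y_0}Y_0\times T_{y_0}F$.

The gradient flow of $f$ converges to a short retraction $\psi':Y\to F$. By Lemma 3.1(c), $\psi'(Y_0)=\{y_0\}$.

We claim that $F$ has Euclidean volume growth. The asymptotic cone of $Y$ is a manifold by (F2). Let $\psi_\infty$ be a blow-down of $\psi$. The same duality argument shows that the preimage of the apex under $\psi_\infty$ has dimension at least $k$.

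A vector $w$ in this preimage satisfies $|wy|\ge|y|$ for all $y$ in the asymptotic cone of $Y_0$, so it is perpendicular to that cone. A ray $v$ from $y_0$ representing its direction thus has $d_{Y_0}(v(t))/t\to1$. By Lemma 3.1(b), $v$ is perpendicular to $Y_0$. It is then tangent to $F$, and so lies in $F$. The asymptotic cone of $F$ therefore has dimension $k$, as claimed.

### Step 2. Parallel fibers

Let $\mathcal S$ be the set of short maps $\sigma:F\to Y$ such that $\sigma(y_0)\in Y_0$ and $b_v\circ\sigma\le b_v$ for every ray $v$ in $F$. Take $\sigma\in\mathcal S$, and put $y=\sigma(y_0)$ and $F'=\sigma(F)$.

Since $b_v\circ\psi'\le b_v$, Lemma 3.3(b) gives $\psi'\sigma=\mathrm{id}$. Thus $\sigma$ is an isometric embedding and $b_v\circ\sigma=b_v$.

For a ray $c$ in $Y_0$, the concave function $b_c\circ\sigma$ has sublinear growth by Lemma 3.3(a). So $b_c$ is constant on $F'$.

For $y'\in Y_0$, applying $\psi'$ gives $|\sigma(z)\,y'|\ge|zy_0|=|\sigma(z)\,y|$. So $F'$ is perpendicular to $Y_0$ at $y$, and Lemma 3.4 yields
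$$T_yY=T_yY_0\times T_yF'.\tag{3}$$

The set $Z=\{\sigma(y_0):\sigma\in\mathcal S\}$ is closed by the Arzelà–Ascoli theorem, and it contains $y_0$. It has two invariance properties.

**(i) For every ray $c$ in $Y_0$, the gradient flow $\Phi_\tau$ of $b_c$ preserves $Z$.**

Let $v$ be a ray in $F$. Apply (F6) with $w=v(t)$ and let $t\to\infty$. Since $b_c$ is constant on $v$, we get $b_v\circ\Phi_\tau\le b_v$. The flow is short and preserves $Y_0$. Hence $\Phi_\tau\sigma\in\mathcal S$.

**(ii) If $y\in Z$, then every simple ray $c$ of $Y_0$ starting at $y$ lies in $Z$.**

Let $\sigma$ and $F'$ be as above. A $b_c$-calibrated ray starting on $F'$ is perpendicular to $F'$, because $b_c$ is constant there. If it starts at $y$, it lies in $Y_0$ by (3) and Lemma 3.1(b), so it equals $c$.

Now take a calibrated ray $c_x$ from $x\in F'$, a geodesic $[xy]\subset F'$, and $t>0$. By (F4), the segments $c_x|_{[0,t]}$, $[xy]$ and $c|_{[0,t]}$ are three sides of a flat rectangle. By (3), there is only one geodesic in $\Sigma_yY$ between the directions of the two sides at $y$. So the diagonal from $y$, and with it the point $c_x(t)$, is uniquely determined. Thus $c_x$ is unique.

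Applying (F4) to arbitrary $x,x'\in F'$ now gives $|c_x(t)\,c_{x'}(t)|=|xx'|$. So $\sigma_t(z)=c_{\sigma(z)}(t)$ is short.

For a ray $v$ in $F$, the identity $b_v\circ\sigma=b_v$ provides a $b_v$-calibrated ray $w$ from $x$ inside $F'$. It is perpendicular to $c_x$, so
$$b_v(c_x(t))\le|c_x(t)\,w(s)|+b_v(x)-s\le\sqrt{t^2+s^2}-s+b_v(x).$$
Letting $s\to\infty$ shows that $\sigma_t\in\mathcal S$. Since $\sigma_t(y_0)=c(t)$, this proves (ii).

### Step 3. The fibers fill $Y$

Suppose that $x\in Y_0\setminus Z$. Let $y\in Z$ be a nearest point, and let $\nu\in\Sigma_yY_0$ be a direction to $x$. Let $c$ be a simple ray of $Y_0$ from $y$.

By (ii) and first variation, $\angle(\nu,c'(0))\ge\pi/2$. By (i), $\langle\nabla b_c,\nu\rangle\le0$. Since $c$ is the only calibrated ray from $y$,
$$-\cos\angle(\nu,c'(0))=db_c(\nu)\le\langle\nabla b_c,\nu\rangle\le0.$$
So every simple ray from $y$ is perpendicular to $\nu$. A metric sphere in $\Sigma_yY_0$ has measure zero, which contradicts Lemma 3.2(b). Hence $Z=Y_0$.

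For each $y\in Y_0$, let $F_y$ be the image of a map $\sigma\in\mathcal S$ with $\sigma(y_0)=y$. If $y$ is a nearest point of $Y_0$ to $x$, then $x\in F_y$ by (3) and Lemma 3.1(b). The $F_y$ are disjoint, since the functions $b_c$ are constant on them and separate the points of $Y_0$.

Thus the $F_y$ partition $Y$. The map $\psi'$ sends each of them isometrically onto $F$, and $b_v\circ\psi'=b_v$ for rays $v$ in $F$.

### Step 4. The product

Apply Steps 1–3 to the retraction $\psi':Y\to F$. We obtain a partition of $Y$ into convex $m$-dimensional sets $H_z\ni z$, $z\in F$, without boundary, on which all the $b_v$ are constant. By Lemma 3.2(a), $H_z=\psi'^{-1}(z)$. So $H_z$ meets $F_y$ in exactly one point $[y,z]$, and $H_{y_0}=Y_0$.

The two sets are perpendicular at $[y,z]$, because $\psi'$ is short, constant on $H_z$ and isometric on $F_y$. By Lemma 3.4, the tangent cone of $Y$ there is the product of their tangent cones.

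A geodesic from $[y,z]$ to $F_{y'}$ is perpendicular to $F_{y'}$ at its end. By Lemma 3.1(b) it lies in $H_z$, so it is also perpendicular to $F_y$. Thus $d_{F_{y'}}$ has nonpositive derivative in every direction of $F_y$ at every point, and it is constant on $F_y$. Consequently
$$d([y,z],F_{y'})=|yy'|,\qquad d([y,z],H_{z'})=|zz'|.$$

The bijection $(y,z)\mapsto[y,z]$ is therefore bi-Lipschitz. The product structure of the tangent cone at $[y',z']$ shows that
$$|[y,z]\,[y',z']|^2=(1+o(1))\,(|yy'|^2+|zz'|^2)\qquad\text{as }(y,z)\to(y',z').$$
So the bijection preserves lengths, and is an isometry.

Finally, by (2), the map $y\mapsto\psi([y,z])$ satisfies the hypotheses of Lemma 3.3(b). It is the identity, so $\psi$ is the projection. ∎

## 5. Two properties of nice spaces

A version of the first lemma for almost submetries is due to Rong and Xu [RX].

**Lemma 5.1.** *In a nice space, the fiber of a regular map $u$ to $\mathbb R^l$ is a topological manifold near every regular point $x$.*

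*Proof.* The cone $T=T_xX$ is nice. Near $x$, each $d_{A_j}$ is, up to a constant, the distance from a nearby sublevel set. So (F2) applies to the blow-up at $x$, and it suffices to treat the fiber of $du$ near the apex of $T$.

Let $V$ be the subspace of the Euclidean factor of $T$ consisting of those $v$ with $du(z+v)=du(z)+du(v)$ for all $z$. Write $T=V\times T'$. By niceness, $T'$ is homeomorphic to a Euclidean space. We use downward induction on $\dim V$.

If $du(V)=\mathbb R^l$, the fiber is a graph over $(V\cap\ker du)\times T'$, so it is a manifold. This includes the case $V=T$, since $du$ is open.

Otherwise choose a small $a\notin du(V)$. A point $z$ of the fiber over $a$ is not in $V$. By homogeneity, the corresponding subspace for $(T,z,du)$ contains both $V$ and the radial direction. By induction, the fiber over $a$ is a manifold. By (F1), the fiber over $0$ is homeomorphic near the apex to an open part of it. ∎

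**Lemma 5.2.** *Let $O$ be an open subset of a nice $n$-dimensional space, and let $P$ be closed in $O$ with $\mathcal H^{n-2}(P)=0$. Then $O\setminus P\to O$ is bijective on $\pi_0$ and $\pi_1$.*

*Proof.* We first cover $P$ by countably many compact sets, on each of which some regular map is injective. This follows the dimension estimates of [BGP].

For $x\in P$, write $T_xO=\mathbb R^l\times T'$, where $T'$ contains no line. From a fixed countable family, choose a closed ball about $x$ and a regular map $u$ from it to $\mathbb R^l$. Choose them so that the defining directions at $x$ approximate the vertices of a regular simplex in $\mathbb R^l$.

No direction annihilated by $du$ has an antipode. Hence there are rational $\delta,r>0$ such that, whenever $0<|xx'|<r$:

1. either $|u(x)-u(x')|\ge\delta|xx'|$, or $\tilde\angle\, x'xx''<\pi-\delta$ for all $x''$ with $|xx''|=|xx'|$;
2. there is $x''$ with $|x'x''|=|xx'|$ and $\tilde\angle\, xx'x''>\pi-\delta$.

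Here $\tilde\angle$ denotes the comparison angle. Suppose that $x,x'$ have the same ball, $u$, $\delta$ and $r$, and that $|xx'|<r$. Then property 2 at $x'$ and property 1 at $x$ give $|u(x)-u(x')|\ge\delta|xx'|$. Closures of small pieces of these countably many classes give the required cover.

By (F1) and Lemma 5.1, we may assume that each piece lies in a chart $\mathbb R^l\times\mathbb R^{n-l}$ in which $u$ is the projection. The piece is the graph of a continuous function over an $\mathcal H^{n-2}$-null compact set. Extend this function by Tietze's theorem and subtract it. In the new chart the piece is itself $\mathcal H^{n-2}$-null, so a generic translate of any finite 2-complex misses it.

Thus maps of a disk missing a given piece form an open dense set. By Baire's theorem, maps missing $P$ are dense. The same holds for paths, and the lemma follows. ∎

## 6. The bundle near the soul

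From now on $X$ is as in Theorem A, with $n=\dim X$ and $m=\dim S$. Fix $\varepsilon$ as in Lemma 2.1. We show that $B_\varepsilon(S)$ is an $\mathbb R^k$-bundle over $S$. If $m=0$, it is a cone neighborhood, homeomorphic to $\mathbb R^n$. So assume $m>0$.

By Corollary C, $T_pS$ is a metric factor of $T_pX$. Hence $\Sigma_pS$ is an iterated space of directions of $X$, and $S$ is a manifold.

Let $\mathcal F$ be the class of pointed spaces $(F,o)$ that occur in Corollary C. It is compact, and its members are $k$-dimensional with Euclidean volume growth.

**Lemma 6.1.** *Every $F\in\mathcal F$ is a manifold. For each $r$ there is $r'$ such that every $F\in\mathcal F$ contains an open $k$-cell between $B_r(o)$ and $B_{r'}(o)$.*

*Proof.* Take $y\in Y_0$ with Euclidean tangent cone, and points $a_0,\dots,a_m\in Y_0$ defining a regular map at $y$. The sets $\{a_j\}\times F$ define a map that is regular at each $(y,z)$, with local fiber $\{y\}\times F$. By (F2) and Lemma 5.1, $F$ is a manifold.

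By (F2), the asymptotic cone of $F$ is then a manifold too. Transferring a cell about its apex to $F$ gives cells containing arbitrarily large balls. Uniformity follows from (F2) and compactness of $\mathcal F$. ∎

Work in the rescaled space $\lambda X$. A *$\delta$-chart at $p\in S$* is an open embedding
$$h:B^S_{1/\delta}(p)\times B^F_{1/\delta}(o)\to\lambda X,\qquad (F,o)\in\mathcal F,$$
that distorts distances by at most $\delta$ and satisfies
$$|h(y,o)\,y|\le\delta,\qquad|\varphi(h(y,z))\,y|\le\delta .$$
For small $\delta$, its image contains $B_{1/(2\delta)}(p)$. By Corollary C and (F2), every $p$ has a $\delta$-chart once $\lambda$ is large.

**Proposition 6.2.** *Given $\delta>0$, for all large $\lambda$ there is a continuous map $\Pi$ from an open subset of $\lambda X$ to $S$, within $\delta$ of $\varphi$, such that every $p\in S$ has a $\delta$-chart with $\Pi (h(y,z))=y$.*

*Proof.* It suffices to work along an arbitrary sequence $\lambda_i\to\infty$. We mostly suppress the index $i$.

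Choose a maximal 1-separated set in $\lambda_iS$. Color it with $J$ colors, $J$ independent of $i$, so that points of equal color are more than $10$ apart. Let $V_j(s)\subset S$ be the open $s$-neighborhood of the points of colors $\le j$. Fix numbers $3=r_0>r_1>\dots>r_J=2$. Call a chart *adapted over $V$* if $\Pi (h(y,z))$ is defined and equals $y$ whenever $y\in V$.

By induction on $j$, we construct maps $\Pi$ with $\sup|\Pi\,\varphi|\to0$, and numbers $\delta_i\to0$, such that every point has a $\delta_i$-chart adapted over $V_j(r_j)$. The case $j=0$ is the existence of charts, and the case $j=J$ is the proposition. For the inductive step, fix
$$r_j>s_1>s_2>s_3>r_{j+1}.$$

*Extending the map.* At each point $q$ of color $j+1$, choose a chart $h_q$ adapted over $V_j(r_j)$. Restrict $\Pi$ to $\Pi^{-1}(V_j(s_1))$. Extend it by $\Pi(h_q(y,z))=y$ for $y\in B_{s_1}(q)$.

The definitions agree on overlaps. Indeed, both values are close to $\varphi$, so on an overlap $y\in V_j(r_j)$, where $h_q$ was already adapted. The old charts remain adapted over $V_j(s_1)$.

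*Adapting the charts.* By a diagonal argument, it suffices to do the following for any sequence $p_i$ and any fixed $R$: along a subsequence, construct charts of radius $R$ at $p_i$, adapted over $V_{j+1}(r_{j+1})$, whose errors tend to zero.

Pass to a limit $Y_0\times F$. Let $h$ be an old chart at $p_i$, and consider the boundedly many $h_q$ with $|qp_i|<R+3$. Each of these charts subconverges to an isometric embedding $Y_0\times F'\to Y_0\times F$ that preserves the first coordinate. This limit is onto by invariance of domain, so it has the form $\mathrm{id}\times\iota$ for a pointed isometry $\iota$.

After composing with embeddings from (F2), we may assume that all the charts have fiber $F$ and converge to the identity on large fixed balls. We modify $h$ near each $q$ in two steps. The modifications for different $q$ have disjoint supports. Put $D(s)=V_j(s)\cap B_s(q)$.

First, over $D(s_2)$ both charts are adapted, so
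$$h^{-1}h_q(y,z)=(y,e_y(z)).$$
The embeddings $e_y:B_{R+3}(o)\to F$ converge to the inclusion, uniformly in $y$. Let $\chi$ be a cutoff function supported in $D(s_2)$ and equal to $1$ on $D(s_3)$. Using (F7) in $F$, replace $h(y,z)$ by $h(y,H_{\chi(y)}(e_y)(z))$. The new chart is still adapted over $V_j(s_1)$, and it equals $h_q$ on $D(s_3)\times B_{R+2}(o)$.

Second, consider $e=h^{-1}h_q$ on $O=B_{s_3}(q)\times B_{R+1}(o)$. It converges to the inclusion, and it is the identity over $V_j(s_3)$. The relative form of (F7) gives a homeomorphism $\hat e$, supported in $O$ and converging to the identity, such that
$$\hat e=e\ \text{ on }B_{r_{j+1}}(q)\times B_R(o),\qquad \hat e=\mathrm{id}\ \text{ over }V_j(r_{j+1}).$$
Here (F7) is applied in the fixed manifold $Y_0\times F$, after identifying large balls of $\lambda_iS$ with open subsets of $Y_0$ by (F2). The colored points subconverge, and the gaps between the radii absorb their dependence on $i$.

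Replacing $h$ by $h\hat e$ for each $q$ completes the induction. ∎

### A section and a bundle neighborhood

Write $N_r=B_r(S)\subset\lambda X$. Lemma 6.1 and Proposition 6.2 give constants $1=R_0<R_1<\dots<R_{2J+1}$, independent of $\lambda$, with the following property for large $\lambda$:

> $(*)$ For every $p\in S$ and $l\le2J$, there is an open embedding $B^S_3(p)\times\mathbb R^k\to N_{R_{l+1}}$ in which $\Pi$ is the projection, and whose image contains $\Pi^{-1}(B_3^S(p))\cap\overline N_{R_l}$.

Indeed, a point of $\overline N_{R_l}$ over $y$ has the form $h(y,z)$ with $|oz|<2R_l+1$. So it suffices to restrict $h$ to a cell containing that ball.

Fix $\lambda$ so large that, in addition, $\overline N_{R_{2J+1}}$ lies in the original tube $N=B_\varepsilon(S)\subset X$. Let $A_j\subset S$ be the closed 2-neighborhood of the points of color $j$.

We construct a continuous section $\sigma$ of $\Pi$ over $A_1\cup\dots\cup A_j$, with values in $N_{R_j}$, by induction on $j$. Each step is Tietze's theorem in the charts $(*)$ with $l=j-1$. This gives a section $\sigma:S\to N_{R_J}$.

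The pair $(\sigma,\Pi)$ is an $\mathbb R^k$-microbundle. By the Kister–Mazur theorem, which holds over paracompact bases [Ki, H], some open neighborhood $E\subset N$ of $\sigma(S)$ is an $\mathbb R^k$-bundle over $S$ with zero section $\sigma$.

### Identifying the bundle with the tube

We use the uniqueness argument for open regular neighborhoods [S2]. Call an open set $O\supset\sigma(S)$ *compressible* if each compact $K\subset O$ lies in a compact $K'\subset O$ with the following property: $K$ can be moved into any prescribed neighborhood of $\sigma(S)$ by a homeomorphism supported in $K'$ that is the identity near $\sigma(S)$.

*The tube $N$ is compressible.* By Lemma 2.1 and (F1), we can first push $K$ into $\overline N_{R_{J+1}}$ while fixing $N_{R_J}$.

For $j=1,\dots,J$, use the charts $(*)$ with $l=J+j$ at the points of color $j$, translated so that $\sigma$ is the zero section. Apply in them a fiberwise radial contraction $\rho_j$ that is the identity near zero, has support in a fixed compact set, and pushes $\Pi^{-1}(A_j)\cap\overline N_{R_{J+j}}$ close to zero. The nesting of the radii ensures that the image of $K$ lies in $\overline N_{R_{J+j}}$ just before $\rho_j$ is applied.

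Radial contractions in fixed charts are equicontinuous along $\sigma(S)$. So a point brought sufficiently close to $\sigma(S)$ stays in the prescribed neighborhood at all later steps. Since the $A_j$ cover $S$, this proves the claim.

The same argument with local trivializations shows that $E$ is compressible.

Now let $e:E\to N$ be an open embedding that is the identity near $\sigma(S)$. Let $K\subset E$ and $L\subset N$ be compact, and choose $K'\subset E$ as above. There is a homeomorphism $\alpha$ of $N$, equal to the identity on a neighborhood $O$ of $\sigma(S)$, with
$$\alpha(L\cup e(K'))\subset e(E).$$
There is also a homeomorphism $\beta$, supported in $e(K')$ and equal to the identity near $\sigma(S)$, with $\beta(e(K))\subset O$.

The embedding $\beta^{-1}\alpha^{-1}\beta e$ agrees with $e$ on $K$ and near $\sigma(S)$, and its image contains $L$. Iterate this along exhaustions of $E$ and $N$, each time including in $K$ the preimage of the previous $L$. The embeddings stabilize to a homeomorphism
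$$E\cong B_\varepsilon(S).\tag{4}$$

## 7. The end of $X$

It remains to show that $X\cong B_\varepsilon(S)$. For $n\le4$ this is known [SY, Y]. If $C_0=S$, which is automatic when $k=1$, it follows from Lemma 2.1 and (F1). So assume that $n\ge5$, $k\ge2$ and $\partial C_0\ne\emptyset$.

**Proposition 7.1.** *The space $X\setminus C_0$ is connected, and $\pi_1(X\setminus C_0)\to\pi_1(X\setminus S)$ is an isomorphism.*

Let $\tilde X$ be the universal cover, and let $C$ and $\tilde S$ be the preimages of $C_0$ and $S$. Both $C$ and its interior $C^\circ=C\setminus\partial C$ deformation retract to $\tilde S$, so they are simply connected. The deformation of $C$ is proper, so
$$H_c^j(C;\mathbb Z_2)=0\qquad\text{for }j>m.\tag{5}$$
By Alexander duality, $\tilde X\setminus C$ is connected.

If $k\ge3$, then $\tilde X\setminus\tilde S$ is simply connected by Lemma 5.2, and we must prove the same for $\tilde X\setminus C$. Lemma 5.2 does this when $\dim C\le n-3$. Two cases remain.

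### Meridians

Put $D=C$ if $\dim C=n-2$, and $D=\partial C$ if $\dim C=n-1$. Let $G\subset D$ be the set of points $x$ at which $\Sigma_xC$ contains $n-1$ directions with pairwise angles $>\pi/2$. It is open and dense in $D$, and $D\setminus G$ has Hausdorff dimension at most $n-3$ by (F3).

At $x\in G$, points of $C$ define a map $u$ to $\mathbb R^{n-2}$ that is regular on both $C$ and $\tilde X$. Its local fibers in $\tilde X$ are surfaces. Its local fibers in $C$ are points in the first case, and arcs ending on $D$ in the second. So $u|_D$ is a local homeomorphism, and $D$ is a continuous graph in a product chart. Hence $G$ is a locally flat submanifold of codimension two. Its meridians bound small disks in the fibers of $u$.

A covering of $\tilde X\setminus D$ on which all meridians act trivially extends over $G$. It then extends over $D\setminus G$ by Lemma 5.2.

By a *limit* we mean a pointed limit $(Y,Z)$ of $(\lambda_i\tilde X,\lambda_iC)$, with $\lambda_i\to\infty$ and base points in $\partial C$. Neither sequence collapses. Define $D(Z)$ and $G(Z)$ as above. Applying (F2) to $u$ on both spaces gives:

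> $(**)$ Let $x\in G(Z)$. For large $i$, the points of $D$ in a neighborhood of fixed rescaled size about the approximations of $x$ lie in one component of $G$. There are meridians of that component converging to a fixed meridian at $x$.

To see the second assertion, transfer a small disk in the fiber through $x$. Its image lies in a fiber of $u_i$ and meets $D$ exactly once. Also by (F2), any homotopy in $Y\setminus D(Z)$ involving such meridians transfers to $\tilde X\setminus D$ for large $i$.

### The case $\dim C=n-2$

Here $k\ge3$, and $G$ is connected by (F3). Choose a boundary point at which the tangent cone of $C$ is $Z=\mathbb R^{n-3}\times[0,\infty)$. The ambient tangent cone is $Y=\mathbb R^{n-3}\times\operatorname{Cone}(\Sigma)$, where $\Sigma$ is a topological 2-sphere. So $Y\setminus Z$ is contractible.

By $(**)$, one meridian, and hence every meridian, is null-homotopic in $\tilde X\setminus C$. Every covering of $\tilde X\setminus C$ therefore extends to $\tilde X$ and is trivial.

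### The case $\dim C=n-1$

Now $G$ can be disconnected by corners of $C$. The next lemma passes these corners by a dimension reduction in the style of Federer.

**Lemma 7.2.** *Fix a covering defined on the complement of $\partial C$ in a neighborhood of $\partial C$. If one meridian of a component of $\partial C$ acts trivially, then all meridians of that component do.*

*Proof.* Give a point of $G$ type 0 if its meridian acts trivially, and type 1 otherwise. The type is locally constant. By $(**)$, after passing to a subsequence, $G(Z)$ inherits a locally constant type in every limit. Call a limit *mixed* if both types occur. Blow-ups of limits are again limits. The boundary of a limit is connected, by (F2) applied to its asymptotic cone.

For a boundary point $y$, let $\rho(y)$ be the supremum of those $r$ for which there are $n-1$ points at distance $r$ from $y$ with pairwise comparison angles at least $\pi/2+1/n$. Points with half-space tangent cones are dense in the boundary and have $\rho>0$. By compactness there is $R$ such that every ball of radius $Rr$ centered on the boundary contains a boundary point with $\rho\ge r$. This holds in every limit, and in $C$ for small $r$.

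*Claim.* Let $Z=\mathbb R^j\times Z'$ be a limit, or let $Z=C$ and $j=0$. If $x$ is in the closure of both types, then either a tangent cone at $x$ is mixed, or some mixed limit splits off $\mathbb R^{j+1}$.

Suppose that no tangent cone at $x$ is mixed. For small $s$, the points of $B_{Rs}(x)$ with $\rho\ge s/2$ then all have the same type. These sets overlap for nearby scales, so this type is independent of $s$. Say it is 0; the other case is symmetric. It follows that $\rho(y)=o(|xy|)$ for points $y\to x$ of type 1.

Choose $y_i\to x$ of type 1 with $\rho(y_i)>0$. Types are invariant under translations of $\mathbb R^j$, so we may take $y_i$ and $x$ to have the same $\mathbb R^j$-coordinate. Let $r_i$ be the supremum of those $r\le|xy_i|$ for which $B_{Rr}(y_i)$ contains a point of type 1 with $\rho\ge r$. Then
$$0<r_i=o(|xy_i|).$$
The ball $B_{2Rr_i}(y_i)$ contains a point with $\rho\ge2r_i$, and this point must have type 0. So a limit of $(r_i^{-1}Z,y_i)$ is mixed.

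At scale $|xy_i|$, the geodesic $[xy_i]$ almost extends beyond $y_i$, by convergence to the tangent cone at $x$. The limit therefore contains an additional line. This proves the claim.

If the lemma fails, the claim gives a mixed limit. Choose one whose Euclidean factor $\mathbb R^j$ has maximal dimension. By the claim, it has a mixed tangent cone $T=\mathbb R^j\times\operatorname{Cone}(\Lambda)$.

If $\dim\Lambda\ge2$, then $\partial T\setminus\mathbb R^j$ is connected, so it contains a point in the closure of both types. Either alternative of the claim at that point contradicts maximality of $j$. If $\dim\Lambda=0$, then $T$ is a half-space, which is not mixed.

So $\Lambda$ is an arc, $j=n-3$, and the two faces of $T$ have different types. After another blow-up at the apex, the ambient limit is $Y=\mathbb R^{n-3}\times\operatorname{Cone}(\Sigma)$. Here $\Sigma$ is a 2-sphere, because $Y$ is a manifold. Thus $Y\setminus\partial T$ is homotopy equivalent to a twice punctured sphere, and the meridians of the two faces are freely homotopic up to orientation. By $(**)$ the faces have the same type, a contradiction. ∎

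We now finish the proof of Proposition 7.1.

At $x\in C^\circ$, apply Theorem B to the tangent cones and a blow-up of the short retraction onto $C_0$. It gives $T_x\tilde X=T_xC\times\mathbb R$. Since $b$ is maximal at $x$, both normal directions start rays calibrated by $b$. By (F4), these two rays vary continuously with $x$.

As $C^\circ$ is simply connected, the rays give an open embedding $C^\circ\times\mathbb R\to\tilde X$. Let $V_+$ and $V_-$ be its two open sides. Both are simply connected.

Take any covering of $\tilde X\setminus C$. It is trivial over $V_\pm$. So any bijection between its sheets over $V_-$ and over $V_+$ extends it across $C^\circ$, or across any chosen open part of $C^\circ$.

In a surface fiber through a point of $G$, the set $C$ is an arc ending at that point. By the Schoenflies theorem, some meridian meets this arc exactly once. The meridian links $\partial C$, so it passes there between $V_-$ and $V_+$. The rest of it is a path $\alpha$ from $V_-$ to $V_+$ in $\tilde X\setminus C$. If we glue the sheets by transport along $\alpha$, this meridian acts trivially.

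*Suppose that $k\ge3$.* By (5), there is an injection
$$H_c^{n-2}(\partial C;\mathbb Z_2)\to H_c^{n-1}(C^\circ;\mathbb Z_2)=\mathbb Z_2 .$$
Each component of $\partial C$ contains a point with a half-space neighborhood, so it contributes a nonzero summand on the left. Hence $\partial C$ is connected.

Extend the covering across $C^\circ$ using one path $\alpha$. By Lemma 7.2 all meridians act trivially, so the covering extends to $\tilde X$. Thus $\tilde X\setminus C$ is simply connected.

*Suppose that $k=2$.* Then $\tilde S$ is the maximum set of $d_{\partial C}$ and has codimension one in $C$. The flat rectangle argument above, applied to $d_{\partial C}$, gives $C\cong\tilde S\times[-a,a]$. Extend the covering across each component of $C^\circ\setminus\tilde S$, using a path $\alpha$ around the adjacent boundary component. By Lemma 7.2, the covering extends to $\tilde X\setminus\tilde S$. Since every covering extends, the map
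$$\pi_1(\tilde X\setminus C)\to\pi_1(\tilde X\setminus\tilde S)$$
is injective. It is also surjective: a loop can be moved to miss $\partial C$ and to cross $C^\circ$ finitely often, and each crossing can be replaced by the corresponding path $\alpha$.

This proves Proposition 7.1. ∎

### End of the proof of Theorem A

Let $W=\{d_S\ge\varepsilon\}$. By Lemmas 2.1 and 5.1, it is a manifold with compact boundary, and this boundary is bicollared in $X$. The inclusion $W\to X\setminus S$ is a homotopy equivalence.

Stop the Sharafutdinov deformation when it reaches $\{d_S=\varepsilon\}$. The stopped deformation is continuous, because $d_S$ strictly decreases whenever a trajectory moves. So $W$ deformation retracts to $\partial W$.

By Lemma 2.1 and (F1), $X\setminus C_0$ is the product of a level set of $d_{C_0}$ with $\mathbb R$. The fundamental group at infinity is therefore stable and equal to $\pi_1(X\setminus C_0)$. By Proposition 7.1, it maps isomorphically to $\pi_1(W)$.

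Now (F8) gives $W\cong\partial W\times[0,\infty)$. Together with (4), this yields
$$X\cong B_\varepsilon(S)\cong E .\qquad∎$$
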